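\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{propE}{Proposition E}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the almost sure growth rate of closed Reeb orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for almost every real-analytic contact form on a closed manifold, and for almost every real-analytic Riemannian metric, the exponential growth rate of the number of closed orbits is at most the topological entropy. For Reeb flows in dimension three, and for geodesic flows of surfaces, the two numbers are almost surely equal. In particular the known exponential lower bounds for fibrewise starshaped hypersurfaces are almost surely of the right order. For almost every contact form of class $C^r$, $4\le r<\infty$, we show that the growth is at most exponential.
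\end{abstract}
\maketitle

\section{Introduction}

Let $Y$ denote a closed real-analytic manifold of dimension $d=2m+1\ge3$ with a real-analytic contact form $\alpha$. Each function $K:Y\to(0,\infty)$ determines a contact form $\alpha/K$, and hence a Reeb flow. We write $P(T)$ for the number of prime closed orbits of period at most $T$, and $\htop$ for the topological entropy. The flow is \textbf{non-degenerate} if no closed orbit, prime or iterated, has $1$ as an eigenvalue of its linearized Poincar\'e map.

The basic example is a unit cotangent bundle $Y\subseteq T^*M$ with its Liouville form. If $K$ is extended to be homogeneous of degree one on the fibres, we obtain the characteristic flow of the \textbf{fibrewise starshaped hypersurface} $\Sigma=\{K=1\}$. When $K^2$ is fibrewise quadratic this is a geodesic flow.

Topology supplies lower bounds for $P(T)$. Suppose the homology of the free loop space of $M$ grows exponentially with length. Then $P(T)$ grows exponentially for bumpy metrics (Gromov \cite{Gr1}) and for all non-degenerate $\Sigma$ (see \cite{Se} and \cite[Section 1]{MMP}). Macarini, Merry and Paternain \cite{MMP} proved the same for the leaf-wise intersections of a generic Hamiltonian diffeomorphism. These results leave open how fast the growth really is, and which invariant of the flow governs it.

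The corresponding problem for diffeomorphisms has a long history. Artin and Mazur \cite{AM} showed that isolated periodic points grow at most exponentially for a dense set of maps, and Bowen \cite{Bo} asked whether the growth rate is generically equal to the entropy. In the sense of Baire category the answer is no. Kaloshin \cite{Ka} found open sets in which generic diffeomorphisms have arbitrarily fast growth, and Asaoka \cite{As} found arbitrarily fast growth densely in open sets of real-analytic area-preserving maps. See also \cite{Be}, and \cite{GH} for contact dynamics. Arnold \cite{Ar2} proposed that an exponential bound should hold if genericity is understood in the sense of measure. The best general result we know of is due to Kaloshin and Hunt \cite{KH}: a prevalent diffeomorphism has at most $\exp(Cn^{1+\delta})$ points of period $n$, for every $\delta>0$. (The paper \cite{KH} contains the full proof in dimension one.)

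In this paper we prove the exponential bound for Reeb flows, and in the analytic category we prove it with the constant predicted by Bowen. We work with three kinds of Banach spaces $\X$. In each case we fix a real-analytic embedding of $Y$ or $M$ in the open cube $(-1,1)^N$, and a bounded neighborhood $U$ of its image in $\mathbb C^N$.
\begin{enumerate}
\item[(a)] \textbf{Analytic contact forms.} $\X$ is the space of real functions on $Y$ which extend to bounded holomorphic functions on $U$, with the quotient supremum norm. We set $K_f:=f$.
\item[(b)] \textbf{Analytic metrics.} $M$ is closed and has dimension at least two. We identify $T^*M$ with $TM\subseteq M\times\R^N$, and $Y$ is the unit sphere bundle. $\X$ is the space of real fibrewise quadratic forms on $T^*M$ induced by bounded holomorphic matrix-valued functions on $U$, again with the quotient norm. We set $K_f:=\sqrt f$.
\item[(c)] \textbf{Contact forms of class $C^r$.} $\X=C^r(Y)$ with $4\le r<\infty$, and $K_f:=f$.
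\end{enumerate}
Every analytic function or metric belongs to a space of type (a) or (b), for $U$ small enough. Let $\X_+$ denote the open set of those $f\in\X$ which are positive on $Y$. To $f\in\X_+$ we associate the Reeb flow of $\alpha/K_f$. In case (b) this is the geodesic flow of the metric dual to $f$.

\begin{defn}\label{def:ae}
A property holds for \textbf{almost every} $f\in\X_+$ if it is prevalent in the sense of Hunt, Sauer and Yorke \cite{HSY}. That is, there exist a Borel set $\mathcal N\subseteq\X$ containing every $f\in\X_+$ for which the property fails, and a compactly supported probability measure $\mu$ on $\X$, such that
\[
\mu\{u\,:\,f_0+u\in\mathcal N\}=0\qquad\text{for \textbf{every} }f_0\in\X.
\]
\end{defn}

Our measure $\mu$ is the law of an explicit random series of polynomials, see \eqref{eq:mu}. The main result is the following.

\begin{thmA}
For almost every analytic contact form, and for almost every analytic Riemannian metric, the flow is non-degenerate and
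\[
\limsup_{T\to\infty}\frac{\log^+P(T)}{T}\le\htop .
\]
\end{thmA}

No hyperbolicity is assumed, and there is no restriction on the dimension or the topology. In dimension three the opposite inequality always holds, by Katok's theory \cite{Kat,LS}. Thus Bowen's formula is almost surely true.

\begin{corB}
For almost every analytic contact form on a closed $3$-manifold, and for almost every analytic Riemannian metric on a closed surface,
\[
\lim_{T\to\infty}\frac{\log^+P(T)}{T}=\htop .
\]
\end{corB}

In higher dimensions we can combine Theorem A with the topological lower bounds.

\begin{corC}
Let $M$ be a closed connected orientable analytic manifold of dimension at least two, which is $(\Lambda,\beta)$-energy hyperbolic in the sense of \cite{MMP} for some free homotopy class $\beta$. Then for almost every analytic fibrewise starshaped hypersurface in $T^*M$,
\[
0<\liminf_{T\to\infty}\frac{\log P(T)}{T}\le\limsup_{T\to\infty}\frac{\log P(T)}{T}\le\htop<\infty .
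\]
\end{corC}

This applies for instance to $(S^2\times S^2)\#(S^2\times S^2)$ and $\mathbb T^4\#\mathbb CP^2$. In finite smoothness we lose the sharp constant but keep the exponential bound.

\begin{thmD}
Let $4\le r<\infty$. For almost every contact form of class $C^r$ the flow is non-degenerate, and there exists $C>0$ such that $P(T)\le e^{CT}$ for all large $T$.
\end{thmD}

Finally, let $\Sigma$ be a smooth fibrewise starshaped hypersurface with Reeb flow $\phi_t$. For a Hamiltonian diffeomorphism $\psi$, let $n(\psi,T)$ denote the number of pairs $(p,\eta)\in\Sigma\times(0,T]$ with $\psi(\phi_\eta(p))=p$. These are the leaf-wise intersections of \cite{MMP}, together with their time-shifts.

\begin{propE}
Let $(\psi_v)$ be a smooth finite-dimensional family of Hamiltonian diffeomorphisms of $T^*M$ such that $v\mapsto\psi_v(q)$ is a submersion for each $q\in\Sigma$. Then $\limsup_{T\to\infty}T^{-1}\log^+n(\psi_v,T)\le\htop$ for Lebesgue almost every $v$.
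\end{propE}

Proposition E is much easier than Theorem A, and its proof follows Arnold's argument in \cite{Ar1}. The perturbation $\psi_v$ acts on an orbit segment only once. A perturbation of the flow acts each time the orbit passes by, and the contributions may cancel if the orbit almost covers a shorter one many times.

\begin{rem}
This cancellation is the main difficulty. The shorter orbit may itself almost cover a still shorter one, and so on, and an induction along such a chain loses too much at each step. The key observation (Proposition \ref{prop:det}) is that at exponentially small scales the chain has at most $2d+2$ steps, since every two steps use up an eigenvalue of one fixed matrix. So no induction on the period is needed. This is a quantitative form of the linear algebra of Shub and Sullivan \cite{SS}, and of the virtual periods of Chow, Mallet-Paret and Yorke \cite{CMY}.

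The use of interpolation polynomials to perturb a single strand of an orbit comes from \cite{KH}, and counting with B\'ezout's theorem goes back to \cite{AM}. The entropy enters through Yomdin's theorem \cite{Yo}. Burguet \cite{Bur} used Yomdin's theory to bound by the entropy the growth of those periodic points of a surface diffeomorphism whose exponents stay away from zero.
\end{rem}

\begin{rem}
We do not prove the sharp bound of Theorem A in the $C^\infty$ category, nor do we prove equality when $d\ge5$.
\end{rem}

\section{Preliminaries}

\subsection{Conventions}

\begin{itemize}
\item We write $\xi:=\ker\alpha$ and $\alpha_f:=\alpha/K_f$. The Reeb field of $\alpha_f$ is $R_f$, and its flow is $\phi_t=\phi^f_t$. Distances on $Y$ refer to a fixed analytic metric.
\item The contact vector field $X_h$ of a function $h$ is defined by $\alpha_f(X_h)=h$ and $i_{X_h}d\alpha_f=(R_fh)\alpha_f-dh$. Replacing $K_f$ by $K_f+\eps K_fh$ replaces $R_f$ by $R_f+\eps X_h$.
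\item We fix $\nu\in\mathbb N$ and work in the closed set
\[
\K=\K_\nu:=\{f\in\X_+\,:\,\|f\|\le\nu,\ K_f\ge1/\nu\}.
\]
The letter $C$ denotes a large constant which depends only on $\X$ and $\nu$ and may change from line to line. Numbered constants are fixed.
\item By Gronwall's inequality, the derivatives of $\phi^f_t(y)$ of order at most three in $(y,t,f)$ are bounded by $e^{C(|t|+1)}$ on $\K$.
\item We set $a:=4$ in cases (a) and (b), and $a:=1$ in case (c).
\end{itemize}

\subsection{Preliminaries on polynomial perturbations}

Let $V_k\subseteq\X$ be the subspace induced by polynomials on $\R^N$ (matrix-valued in case (b)) of degree at most $2^k$. Its dimension $N_k$ is at most $C2^{kN}$. Choose an Auerbach basis $(e_{k,i})$ of $V_k$, so that the basis vectors and the coordinate functionals all have norm one. We let $\mu$ be the law of
\begin{equation}\label{eq:mu}
u=\sum_{k\ge1}\frac{1}{2^kN_k}\sum_{i=1}^{N_k}x_{k,i}\,e_{k,i},
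\end{equation}
where the $x_{k,i}$ are independent and uniformly distributed in $[-1,1]$. The support of $\mu$ is compact. We shall use the following classical facts, in which the $C^r$ norms are taken on $[-1,1]^N$.

\begin{lem}\label{lem:approx}
Let $g$ be a function supported in $[-1,1]^N$, and let $D\ge1$.
\begin{enumerate}
\item If $g$ is of class $C^3$, there is a polynomial $p$ of degree at most $D$ with $\|g-p\|_{C^2}\le C\|g\|_{C^3}/D$.
\item If $|\partial^\beta g|\le B\,C^{|\beta|}(|\beta|!)^2$ for all $\beta$, there is a polynomial $p$ of degree at most $D$ with $\|g-p\|_{C^2}\le CBe^{-\sqrt D/C}$.
\item Every polynomial $p$ of degree at most $D$ satisfies $\|p\|_{C^r}\le CD^{2r}\|p\|_{C^0}$ and $\sup_U|p|\le C^D\|p\|_{C^0}$.
\end{enumerate}
\end{lem}

Part (1) is Jackson's theorem, see \cite{BBL}. Part (3) consists of the inequalities of Markov and Bernstein. For (2) one truncates the Chebyshev expansion of $g$, whose coefficients decay like $Be^{-\sqrt{|\beta|}/C}$. We call the least possible $B$ in (2) the \textbf{Gevrey norm} of $g$. There exist cut-off functions of finite Gevrey norm, and all our cut-off functions are taken of this kind. Functions on $Y$ or $M$ are extended to the cube using an analytic retraction and a fixed cut-off.

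\subsection{Returns}

Let $S_y$ be the image under the exponential map of a small disc of fixed radius in $\xi_y$. Fix $\tau>0$ so small that for all $f\in\K$ and $y\in Y$ the map
\[
[-4\tau,4\tau]\times S_y\to Y,\qquad(s,z)\mapsto\phi_s(z),
\]
is an embedding. We call its image the \textbf{flow box} at $y$. The coordinates $(s,z)$ are uniformly $C^3$. In cases (a) and (b) they extend holomorphically to complex neighborhoods of uniform size. Two crossings of $S_y$ by the same orbit are more than $8\tau$ apart in time, and
\begin{equation}\label{eq:speed}
|s|/C\le\dist(\phi_sy,y)\le C|s|\qquad\text{for }|s|\le4\tau .
\end{equation}

Cover $Y$ by finitely many closed balls, each carrying an analytic symplectic frame of $(\xi,d\alpha)$. Multiplying these frames by $\sqrt{K_f}$ gives symplectic frames for $d\alpha_f$. Fix $\eps_0>0$ so small that the $\eps_0$-neighborhood of any $y$ lies in one of the balls, and in the part $|s|<\tau/2$ of the flow box at $y$. If $\dist(\phi_ty,y)\le\eps_0$, let
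\[
A(y,t)\in\Sp(2m)
\]
be the matrix of $D\phi_t:\xi_y\to\xi_{\phi_ty}$ in the frame of such a ball. For a closed orbit this is the linearized Poincar\'e map. A change of ball changes the coefficients of the characteristic polynomial of $A(y,t)$ by at most $e^{C(t+1)}\dist(\phi_ty,y)$. Errors of this size will be harmless, and we suppress the ball from the notation.

\begin{defn}
Let $T\ge1$, $0<\delta<1$ and $0<\eps\le\eps_0$. A pair $(y,t)$ with $4\tau\le t\le T$ is an \textbf{$\eps$-return} if $\dist(\phi_ty,y)\le\eps$. It is \textbf{$\delta$-simple} if
\[
\dist(\phi_sy,y)\ge\delta\qquad\text{for }\tau\le s\le t-\tau .
\]
An $\eps$-return is \textbf{resonant} if $|\det(A(y,t)-\zeta)|\le\eps$, in one of the balls, for some root of unity $\zeta$ of order at most $T^2$. We denote by $E(T,\delta,\eps)$ the closed set of all $f\in\K$ which have a $\delta$-simple resonant $\eps$-return.
\end{defn}

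\section{Simple returns}

In this section we show that simple returns are rarely resonant. Throughout we write
\[
\Theta:=T+\log(1/\delta).
\]

\begin{prop}\label{prop:prob}
For every $f_0\in\X$,
\[
\mu\{u\,:\,f_0+u\in E(T,\delta,\eps)\}\le\exp(C\Theta^a)\,\eps^{1/2m}.
\]
\end{prop}

\subsection{Controlling a simple return}

We equip $\Sp(2m)$ with a left-invariant metric.

\begin{lem}\label{lem:control}
There exists $k=k(\Theta)$ with $2^k\le\exp(C\Theta^a)$ and the following property. Let $f\in\K$, let $(y,t)$ be a $\delta$-simple $\eps_0$-return, and let $\mathcal L$ be the derivative at $f$ of the map
\[
f\mapsto\bigl(\phi^f_t(y),A(y,t)\bigr)\in Y\times\Sp(2m).
\]
Then $\mathcal L$ has a right inverse with values in $V_k$ and norm at most $\exp(C\Theta^a)$.
\end{lem}

\begin{proof}[Proof in cases (a) and (c)]
Vary $K_f$ in the direction $K_fh$. The first variation of $\phi_t$ is
\begin{equation}\label{eq:var}
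D\phi_t\cdot X_H,\qquad\text{where }H:=\int_0^th\circ\phi_s\,ds .
\end{equation}
In particular $\mathcal L$ extends to all $C^2$ directions, with norm at most $e^{CT}$.

Suppose $h$ vanishes near $y$ and near $\phi_ty$. Then $R_fH=0$ near $y$, so $H=H(z)$ in the flow box at $y$, and $\mathcal L(K_fh)$ depends only on the $2$-jet of $H(z)$ at $z=0$. The $1$-jet of $H$ determines $X_H(y)$, which can be any vector. If the $1$-jet vanishes then $\phi_ty$ does not move, and $A^{-1}\delta A$ is the Hamiltonian matrix of the Hessian of $H$, which can be any element of $\mathfrak{sp}(2m)$. Thus the map from $2$-jets to the target of $\mathcal L$ is a block triangular isomorphism, with inverse bounded by $e^{CT}$.

We now realize a given $2$-jet. Let $z_1,\dots,z_J$ be the points at which the orbit of $y$ crosses $S_y$ at times in $(0,t-\tau)$. Then $J\le T/\tau$, and $|z_j|\ge\delta/C$ because the return is simple. Fix cut-off functions $b(s)\ge0$, supported in $(\tau,2\tau)$ with integral one, and $\chi(z)$, supported in $S_y$ and equal to one near $0$. Set
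\[
w(z):=\prod_{j=1}^J\frac{|z-z_j|^4}{|z_j|^4}\quad\text{in case (a)},\qquad w(z):=\chi(Cz/\delta)\quad\text{in case (c)}.
\]
Then $w(0)=1$, and the $2$-jet of $w$ vanishes at each $z_j$. For a polynomial $Q$ of degree at most two put
\[
h:=b(s)\chi(z)w(z)Q(z).
\]
Only the first passage of the orbit through the support of $h$ contributes to the $2$-jet of $H$ at $y$. Hence this jet equals that of $wQ$, and it can be prescribed by choosing $Q$.

In case (a) the polynomial $w$ is bounded by $(C/\delta)^{4J}\le\exp(C\Theta^2)$ on a fixed complex ball. So we obtain a right inverse of $\mathcal L$ whose values on unit vectors have Gevrey norm at most $\exp(C\Theta^2)$. In case (c) these values have $C^3$ norm at most $\exp(C\Theta)$.

Apply Lemma \ref{lem:approx} to the images of an orthonormal basis, with $D=2^k$ comparable to $C\Theta^4$ in case (a) and to $\exp(C\Theta)$ in case (c). The $C^2$ errors can be made so small that we get a linear map $\mathcal R$ into $V_k$ with $\|\mathcal{LR}-\mathrm{id}\|\le1/2$. By part (3) of the lemma, $\|\mathcal R\|\le\exp(C\Theta^a)$. The required right inverse is $\mathcal R(\mathcal{LR})^{-1}$.
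\end{proof}

\subsection{The Riemannian case}

A variation of the metric cannot be localized in phase space, so here we must also deal with strands which cross in $M$.

\begin{proof}[Proof of Lemma \ref{lem:control} in case (b)]
Identify $Y$ with the unit cotangent bundle of $f$. Varying $f$ by a quadratic form $V$ corresponds to $h=V/2$ in \eqref{eq:var}. Let $c:[0,t]\to M$ be the geodesic determined by $y$. We may assume that $\tau$ is small compared to the injectivity and analyticity radii, and that $\eps_0$ is small compared to $\tau$. Let $\mathcal B$ be the ball of radius $10\tau$ about $c(0)$.

Take Fermi coordinates $(x_0,x)$ along the initial arc of $c$, with momenta $(p_0,p)$. Our variations will be supported in the slab $\{\tau\le x_0\le2\tau,\ |x|\le\tau\}$, which the last passage of $c$ through $\mathcal B$ does not reach. Let $c_1,\dots,c_J$ be the passages through $\mathcal B$, other than the first, which meet the slab. Then $J\le T/\tau$. Let $\varrho_j$ be the squared distance to the geodesic extending $c_j$. It is holomorphic and bounded by $1$ on a complex neighborhood of $\mathcal B$ of uniform size.

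We claim that
\begin{equation}\label{eq:far}
\max_{\tau\le s\le2\tau}\varrho_j(c(s))\ge e^{-C\Theta}.
\end{equation}
Let $\iota$ be the flip $p\mapsto-p$. If $c([\tau,2\tau])$ lies within a small distance $\eta$ of the extension of $c_j$, then either $y$ or $\iota y$ lies within $C\eta$ of $\phi_uy$ for some $u\in[\tau,t-\tau]$. In the first case $C\eta\ge\delta$. In the second case apply $\phi_{-u/2}$. Since $\phi_{-u/2}\iota=\iota\phi_{u/2}$, we find that $\phi_{u/2}y$ lies within $e^{CT}\eta$ of its own flip, whence $\eta\ge e^{-CT}$. This proves \eqref{eq:far}.

The function $\log|\varrho_j\circ c|$ is subharmonic and non-positive on a fixed neighborhood of $[\tau,2\tau]$. By Jensen's formula, \eqref{eq:far} implies $\int_\tau^{2\tau}\log\varrho_j(c(s))\,ds\ge-C\Theta$. Set $w:=\prod_j\varrho_j^2$. By convexity of the exponential,
\begin{equation}\label{eq:weight}
\int b(s)\,w(c(s))\,ds\ge\exp(-C\Theta^2).
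\end{equation}

Along the first passage, $(x_0,x,p)$ are coordinates on $Y$, and $p_0=1+O(|x|^2+|p|^2)$. Consequently the quadratic forms
\[
a_0(x_0,x)\,p_0^2+\langle a_1(x_0,x),p\rangle\,p_0+\langle a_2(x_0)p,p\rangle
\]
realize every $2$-jet in $(x,p)$ which depends analytically on $x_0$. Given a polynomial $Q(z)$ of degree at most two in the flow box coordinates, we may therefore choose such a form $V_Q$, linearly in $Q$, so that $V_Q/2$ has the same $2$-jet as $Q(z)$ at each point of this passage. Put
\[
V:=b(x_0)\chi(x)\,w\,V_Q ,
\]
where now $\chi$ is supported in $\{|x|<\tau\}$. The $2$-jet of $w$ vanishes along every $c_j$. So $H$ has the same $2$-jet at $y$ as $WQ$, where $W(z)$ is the integral of $b\chi w$ over the first passage of the orbit of $z$.

We have $\|W\|_{C^2}\le C$, and $W(0)\ge\exp(-C\Theta^2)$ by \eqref{eq:weight}. Thus every $2$-jet of unit size is realized by some $V$ of Gevrey norm at most $\exp(C\Theta^2)$. We conclude as in case (a).
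\end{proof}

\subsection{The measure of the resonant parameters}

\begin{lem}\label{lem:haar}
Let $|\zeta|=1$ and $L\ge2$. The set of $A\in\Sp(2m)$ with $\|A\|\le L$ and $|\det(A-\zeta)|\le\eps$ has Haar measure at most $L^C\eps^{1/2m}$.
\end{lem}

\begin{proof}
Let $J_0$ be the standard complex structure, and put $z=e^{i\vartheta}$. Diagonalizing $J_0$, one sees that $z^m\det(Ae^{\vartheta J_0}-\zeta)$ is a polynomial of degree $2m$ in $z$. Its leading coefficient is $(-\zeta)^m$ times the determinant of the complex linear part of $A$, and that determinant has modulus at least one because $A$ is symplectic. So the polynomial has modulus at most $\eps$ only within $\eps^{1/2m}$ of its roots, that is, for a set of $\vartheta$ of measure at most $C\eps^{1/2m}$.

Haar measure and the set $\{\|A\|\le L\}$ are invariant under right multiplication by $e^{\vartheta J_0}$, and this set has measure at most $L^C$. Now average over $\vartheta$.
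\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:prob}]
We may assume that $\eps\le\exp(-C\Theta^a)$ for any convenient $C$, since otherwise there is nothing to prove.

Suppose $(y_0,t_0)$ is a $\delta$-simple resonant $\eps$-return for $f$. Consider the pairs $(y,t)$ such that $t_0-\eps\le t\le t_0$ and $y$ lies within $\eps$ of the arc $\{\phi_sy_0:|s|\le e^{-C\Theta}\}$. Sliding along the arc conjugates $A$, up to an error $e^{CT}\eps$. Hence all these pairs are $\delta/2$-simple resonant $\eps'$-returns, with $\eps':=e^{CT}\eps$. They fill a subset of $Y\times[0,T]$ of volume at least $e^{-C\Theta}\eps^d$.

Let $E'(y,t)$ be the set of $f\in\K$ for which $(y,t)$ is a $\delta/2$-simple resonant $\eps'$-return. By Fubini's theorem it suffices to prove that for each fixed $(y,t)$,
\begin{equation}\label{eq:fixed}
\mu\{u\,:\,f_0+u\in E'(y,t)\}\le\exp(C\Theta^a)\,\eps^{d+1/2m}.
\end{equation}
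There are at most $CT^4$ choices of a ball and a root of unity $\zeta$, so we may fix both.

Take $k$ from Lemma \ref{lem:control}, applied with $\delta/2$, and freeze all variables in \eqref{eq:mu} except $x=(x_{k,i})_i$. Put
\[
F(x):=\bigl(\phi^{f_0+u}_t(y),A(y,t)\bigr),\qquad q:=d+\dim\Sp(2m).
\]
Let $L=\exp(C\Theta^a)$ with $C$ large. Then $N_k\le L$, and the first two derivatives of $F$ are bounded by $L$ near the points of $E'(y,t)$. At these points $DF$ has a right inverse bounded by $L$. By the Cauchy--Binet formula, some $q\times q$ minor of $DF$ has modulus at least $L^{-C}$.

Fix one of the at most $L^q$ sets of $q$ coordinates, and freeze the others as well. Divide $[-1,1]^q$ into $L^C$ equal cubes, so small that the following holds. If a cube contains a point of $E'(y,t)$ at which our minor has modulus at least $L^{-C}$, then $F$ is injective on that cube, with Jacobian at least $L^{-C}/2$. On $E'(y,t)$ the map $F$ takes values in
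\[
\{y':\dist(y',y)\le\eps'\}\times\{A:\|A\|\le e^{CT},\ |\det(A-\zeta)|\le\eps'\}.
\]
By Lemma \ref{lem:haar} this set has volume at most $e^{CT}\eps^{d+1/2m}$. Change variables on each cube, and sum over the cubes and the sets of coordinates. This gives \eqref{eq:fixed}.
\end{proof}

\section{Returns which are not simple}

This section contains the central argument. It involves no probability, and is the same in all three cases.

\begin{prop}\label{prop:det}
There exists $C_0$ with the following property. Let $T\ge C_0$, and let $\sigma_0,\dots,\sigma_{2d+2}$ satisfy $\sigma_0\ge C_0T$ and $\sigma_{j+1}\ge C_0\sigma_j$. Suppose that $f\in\K$ lies in none of the sets
\begin{equation}\label{eq:bad}
E\bigl(T,e^{-2\sigma_j},e^{-\sigma_{j+1}/C_0}\bigr),\qquad0\le j\le2d+1 .
\end{equation}
Then the linearized Poincar\'e map $A$ of every prime closed orbit of period at most $T$ satisfies $|\det(A-\zeta)|\ge e^{-\sigma_{2d+2}}$ for all roots of unity $\zeta$ of order at most $T^2$.
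\end{prop}

Fix a prime closed orbit $\gamma:\R/\ell\Z\to Y$ with $\ell\le T$. Put $y:=\gamma(0)$ and $q_0:=\lceil T/\tau\rceil$. We assume that $T$ is large, so that $q_0\le T^2$.

\subsection{Approximate periods}

Define
\[
\Delta(t):=\max_u\,\dist\bigl(\gamma(u+t),\gamma(u)\bigr),\qquad t\in\R/\ell\Z .
\]
This function is even and subadditive, and it vanishes only at $0$. Let $|t|$ denote the distance to $0$ in $\R/\ell\Z$. By \eqref{eq:speed} and Gronwall's inequality,
\begin{equation}\label{eq:Delta}
|t|/C\le\Delta(t)\le C|t|\quad\text{if }|t|\le4\tau,\qquad\Delta(t)\le e^{CT}\dist(\gamma(t),y).
\end{equation}

Suppose $\sigma\ge C_0T$ and $\Delta(t)\le e^{-\sigma}$. By Dirichlet's principle there exists $1\le q\le q_0$ with $|qt|\le\tau$. Then $|qt|\le C\Delta(qt)\le Cqe^{-\sigma}$. Hence $t$ lies within $Ce^{-\sigma}$ of a point $t^*$ of order at most $q_0$, and $\Delta(t^*)\le C_1e^{-\sigma}$ for some constant $C_1\ge1$.

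Let $G_\sigma\subseteq\R/\ell\Z$ be the subgroup generated by all points $t^*$ of order at most $q_0$ with $\Delta(t^*)\le C_1e^{-\sigma}$. These finite cyclic groups decrease as $\sigma$ increases. Let $t_\sigma:=\ell/|G_\sigma|\in(0,\ell]$.

\begin{lem}\label{lem:group}
We have $|G_\sigma|\le q_0$ and $\Delta(t_\sigma)\le e^{T-\sigma}$. The pair $(y,t_\sigma)$ is an $e^{-2\sigma}$-simple return.
\end{lem}

\begin{proof}
Adjoin the generators one at a time. If the group obtained so far has order at most $q_0$, then the next one, $G$, has order at most $q_0^2$. Each element of $G$ is a sum of at most $|G|$ generators, so $\Delta\le C_1q_0^2e^{-\sigma}\le e^{T-\sigma}$ on $G$. The number $\ell/|G|$ is at least $4\tau/q_0^2$. If it were at most $4\tau$, then \eqref{eq:Delta} would give $\Delta(\ell/|G|)\ge1/(Cq_0^2)$, which is impossible. Thus $\ell/|G|>4\tau$ and $|G|\le q_0$. By induction the first two claims hold, and $t_\sigma>4\tau$.

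If $\dist(\gamma(s),y)<e^{-2\sigma}$, then $\Delta(s)\le e^{-\sigma}$. So $s$ lies within $Ce^{-\sigma}<\tau$ of $G_\sigma$, and therefore $s\notin[\tau,t_\sigma-\tau]$.
\end{proof}

\subsection{Periods and eigenvalues}

Fix a chart about $y$. When $\Delta(t)$ is small, let $B_t$ be the $d\times d$ matrix of $D\phi_t(y)$ in this chart. Put $p_k(z):=1+z+\dots+z^{k-1}$.

\begin{lem}\label{lem:linear}
Let $k\ge2$ and $4\tau\le t<kt\le\ell$, and suppose $\Delta(t)\le e^{-CT}$. Then
\[
\|B_{kt}-B_t^k\|\le e^{CT}\Delta(t),\qquad|\det p_k(B_t)|\le e^{CT}\Bigl(\Delta(t)+\frac{\Delta(kt)}{\Delta(t)}\Bigr).
\]
\end{lem}

\begin{proof}
The points $y_i:=\gamma(it)$, $0\le i\le k$, lie within $q_0\Delta(t)$ of $y$. Hence $D\phi_t=B_t+O(e^{Ct}q_0\Delta(t))$ on their convex hull in the chart. The first estimate follows from the chain rule, since $kt\le T$.

The vectors $v_i:=y_{i+1}-y_i$ have length at most $C\Delta(t)$, and they satisfy $v_{i+1}=B_tv_i+O(e^{Ct}q_0\Delta(t)^2)$. Iterating and summing,
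\[
y_k-y_0=p_k(B_t)v_0+O\bigl(e^{CT}\Delta(t)^2\bigr).
\]
Now $|y_k-y_0|\le C\Delta(kt)$, and $|v_0|\ge e^{-CT}\Delta(t)$ by \eqref{eq:Delta}. This bounds the least singular value of $p_k(B_t)$. The other singular values are at most $e^{CT}$.
\end{proof}

\begin{lem}\label{lem:root}
Let $B$ be a $d\times d$ matrix with $\|B^\kappa\|\le e^{CT}$. Suppose $k\ge2$, $k\kappa\le q_0$ and $|\det p_k(B^\kappa)|\le\eta$, where $\eta\le e^{-C'T}$ with $C'$ large. Then $B$ has an eigenvalue within $e^{CT}\eta^{1/d}$ of a number $\zeta$ with $\zeta^{k\kappa}=1$ and $\zeta^\kappa\ne1$.
\end{lem}

\begin{proof}
Some eigenvalue $\lambda$ satisfies $|p_k(\lambda^\kappa)|\le\eta^{1/d}$. Multiplying by $\lambda^\kappa-1$ gives $|\lambda^{k\kappa}-1|\le e^{CT}\eta^{1/d}$. So $\lambda$ lies within $e^{CT}\eta^{1/d}$ of some $\zeta$ with $\zeta^{k\kappa}=1$. If $\zeta^\kappa$ were $1$, then $p_k(\lambda^\kappa)$ would be close to $k$.
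\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:det}]
Write $t_j:=t_{\sigma_j}$. Each $t_{j+1}$ is an integer multiple of $t_j$, and $\ell$ is an integer multiple of them all.

We first show that $t_j=t_{j+1}$ for some $j\le2d+1$. Suppose instead that $t_0<t_1<\dots<t_{2d+2}$, and let $j\in\{0,2,\dots,2d\}$. Since $t_j$ has order at most $q_0$ and does not belong to $G_{\sigma_{j+1}}$, we have $\Delta(t_j)>e^{-\sigma_{j+1}}$. On the other hand $\Delta(t_{j+2})\le e^{T-\sigma_{j+2}}$. Put $k:=t_{j+2}/t_j$ and $\kappa:=t_j/t_0$. Lemma \ref{lem:linear} gives
\[
|\det p_k(B_{t_j})|\le e^{CT}\bigl(e^{-\sigma_j}+e^{\sigma_{j+1}-\sigma_{j+2}}\bigr)\le e^{CT-\sigma_0},
\]
and also $\|B_{t_j}-B_{t_0}^\kappa\|\le e^{CT-\sigma_0}$. Both matrices have norm at most $e^{Ct_j}$, and $kt_j\le T$. Therefore
\[
|\det p_k(B_{t_0}^\kappa)|\le e^{CT-\sigma_0}.
\]
By Lemma \ref{lem:root}, the matrix $B_{t_0}$ has an eigenvalue within $e^{CT-\sigma_0/d}$ of a number $\zeta_j$ with
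\[
\zeta_j^{\,t_{j+2}/t_0}=1,\qquad\zeta_j^{\,t_j/t_0}\ne1 .
\]
These relations show that $\zeta_0,\zeta_2,\dots,\zeta_{2d}$ are distinct. They are all roots of $z^{\ell/t_0}=1$, so their mutual distances are at least $1/q_0$. If $C_0$ is large, it follows that the $d\times d$ matrix $B_{t_0}$ has $d+1$ distinct eigenvalues. This is absurd.

So let $t:=t_j=t_{j+1}$. By Lemma \ref{lem:group}, applied at both scales, $(y,t)$ is an $e^{-2\sigma_j}$-simple $e^{T-\sigma_{j+1}}$-return. We claim that $t=\ell$. If not, apply Lemmas \ref{lem:linear} and \ref{lem:root} with $k=\ell/t$ and $\kappa=1$. Since $\Delta(\ell)=0$, we obtain a root of unity $\zeta\ne1$ of order at most $q_0$ with
\[
|\det(B_t-\zeta)|\le e^{CT-\sigma_{j+1}/d}.
\]
The flow preserves $R_f$ and $\xi$, so
\[
\det(B_t-\zeta)=(1-\zeta)\det(A(y,t)-\zeta)+O\bigl(e^{CT}\Delta(t)\bigr).
\]
As $|1-\zeta|\ge1/q_0$, we see that $(y,t)$ is a resonant $e^{-\sigma_{j+1}/C_0}$-return when $C_0$ is large. This contradicts the hypothesis on $f$.

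Thus $(y,\ell)$ is $e^{-2\sigma_j}$-simple. Using the hypothesis once more, we get $|\det(A-\zeta)|>e^{-\sigma_{j+1}/C_0}\ge e^{-\sigma_{2d+2}}$ for all the roots of unity in question.
\end{proof}

\subsection{Almost sure non-degeneracy}

\begin{thm}\label{thm:nondeg}
Let $b:=a^{2d+2}$. For almost every $f\in\X_+$ the flow is non-degenerate, and there exists $C$ such that for all large $T$, every prime closed orbit of period at most $T$ satisfies
\begin{equation}\label{eq:nondeg}
|\det(A-1)|\ge\exp(-CT^b).
\end{equation}
\end{thm}

\begin{proof}
Fix $\nu$. For an integer $T\ge C_0$ put $\sigma_0:=C_0T$ and $\sigma_{j+1}:=C_2\sigma_j^a$, where $C_2\ge C_0$ is a large constant. By Proposition \ref{prop:prob}, for every $f_0$ the probability that $f_0+u$ lies in the $j$th set in \eqref{eq:bad} is at most
\[
\exp\Bigl(C(3\sigma_j)^a-\frac{C_2\sigma_j^a}{2mC_0}\Bigr)\le e^{-T}.
\]
Let $\mathcal N_\nu$ be the Borel set of those $f\in\K_\nu$ which lie in one of the sets \eqref{eq:bad} for infinitely many $T$. By the Borel--Cantelli lemma, $\mathcal N:=\bigcup_\nu\mathcal N_\nu$ satisfies the condition of Definition \ref{def:ae}.

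If $f\in\X_+\setminus\mathcal N$, then Proposition \ref{prop:det} applies for all large $T$, with $\sigma_{2d+2}\le CT^b$. This gives \eqref{eq:nondeg}. Any given orbit and any given root of unity are covered once $T$ is large, so the flow is non-degenerate.
\end{proof}

\section{Counting non-degenerate orbits}

We now turn \eqref{eq:nondeg} into a count. We need Yomdin's reparametrization theorem \cite{Yo,Gr2} (see also \cite{Buz}). Applied to each dynamical ball of a minimal cover, it takes the following form.

\begin{thm}[Yomdin]\label{thm:yomdin}
Let $\phi_t$ be a $C^\infty$ flow on a closed $d$-manifold, and let $\eps>0$. There exists $C_\eps$ such that for every $T\ge1$ the manifold is covered by the images of at most $C_\eps e^{(\htop+\eps)T}$ smooth maps $\varsigma$, defined on $[0,1]^d$, with $\|D(\phi_t\circ\varsigma)\|\le1$ for $0\le t\le T$.
\end{thm}

We also use the following standard consequence of the contraction principle. Norms on $\R^n$ are maximum norms, and the constants do not depend on $n$.

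\begin{lem}\label{lem:newton}
Let $L\ge1$, and let $G$ be an $\R^n$-valued map on the ball of radius $1/L$ about $x\in\R^n$. Suppose $G(x)=0$, $\|DG(x)^{-1}\|\le L$ and $\|D^2G\|\le L$. Put $\eta:=1/(4L^2)$. Then $G$ has no other zero within $\eta$ of $x$. Moreover, every $\widetilde G$ with $\|\widetilde G-G\|_{C^1}\le\eta/(8L)$ has a non-degenerate zero within $\eta/4$ of $x$.
\end{lem}

\begin{prop}\label{prop:count}
Suppose that a Reeb flow is real-analytic and satisfies \eqref{eq:nondeg} for some $b\ge1$ and all large $T$. Then for each $\eps>0$ there exists $C'$ such that for all large $T$,
\[
P(T)\le\exp\bigl((\htop+\eps)T+C'\sqrt T\log T\bigr).
\]
\end{prop}

\begin{proof}
The Reeb field extends holomorphically to a complex neighborhood of $Y$. By Gronwall's inequality there exists $C_3$ with the following property. Put $\rho_1:=\exp(-C_3\sqrt T)$. For $y\in Y$ and $0\le t\le\sqrt T$, the map $(x,\vartheta)\mapsto\phi_{t+\vartheta}(x)$, written in the exponential charts at $y$ and $\phi_ty$, is holomorphic and bounded by $1$ on the polydisc of radius $\rho_1$.

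Let $\rho:=\rho_1^2$. Subdividing the cubes in Theorem \ref{thm:yomdin}, we cover $Y$ by at most
\[
CC_\eps\,\rho^{-d}e^{(\htop+\eps)T}
\]
sets $W$ such that $\phi_t(W)$ has diameter at most $\rho$ for $0\le t\le T$. Cover $(0,T]$ by at most $2T/\rho$ intervals $I$ of length $\rho$. It suffices to show that for each pair $(W,I)$, at most $\exp(C'\sqrt T\log T)$ prime closed orbits meet $W$ and have period in $I\cap(0,T]$.

Choose one such orbit, passing through $y_0\in W$ and with period $\ell_0$. Put $q:=\lceil\ell_0/\sqrt T\rceil$ and $t_*:=\ell_0/q$. Consider the system
\begin{equation}\label{eq:system}
x_{i+1}=\phi_{t_*}(x_i)\quad(0\le i\le q-2),\qquad x_0=\phi_{t_*+\vartheta}(x_{q-1}).
\end{equation}
Here $x_i$ lies in the exponential chart at $\phi_{it_*}y_0$, the point $x_0$ is confined to the hyperplane $S_{y_0}$, and $\vartheta\in\R$. This is a system $G=0$ of $qd$ equations in $qd$ unknowns.

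Each of our orbits crosses $S_{y_0}$ within time $C\rho$ of its visit to $W$. It therefore gives a solution of \eqref{eq:system} of size at most $C\rho\le\rho_1/4$, and different orbits give different solutions.

To invert $DG$ at such a solution, eliminate $x_1,\dots,x_{q-1}$ in turn. What remains is the map
\[
(v,\vartheta)\mapsto(D\phi_\ell-1)v+\vartheta R_f,\qquad v\in TS_{y_0},
\]
where $\ell$ is the period. Modulo $R_f$ this map is conjugate to $A-1$, by a bounded conjugacy. So \eqref{eq:nondeg} gives $\|DG^{-1}\|\le\exp(CT^b)$. Thus Lemma \ref{lem:newton} applies at each of our solutions, with $L=\exp(CT^b)$.

Replace each equation by its Taylor polynomial of degree $D:=\lceil T^{b+1}\rceil$. Each equation involves at most $2d+1$ variables. By Cauchy's estimates the resulting system $\widetilde G$ satisfies
\[
\|\widetilde G-G\|_{C^1}\le C\rho_1^{-1}(2/3)^D
\]
on the polydisc of radius $\rho_1/2$. For large $T$ this is far smaller than $L^{-3}$. By Lemma \ref{lem:newton}, our solutions give rise to distinct non-degenerate zeros of $\widetilde G$. By B\'ezout's theorem the number of such zeros is at most
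\[
D^{qd}\le\exp(C'\sqrt T\log T).\qedhere
\]
\end{proof}

\begin{rem}
Analyticity is used here to absorb the very weak bound \eqref{eq:nondeg}: an accuracy of $\exp(-T^b)$ costs only a degree polynomial in $T$. Since the degree is paid once for each block of length $\sqrt T$, it has no effect on the exponential rate.
\end{rem}

\section{Proof of Theorem A}

\begin{proof}[Proof of Theorem A]
By Theorem \ref{thm:nondeg}, in cases (a) and (b) almost every $f$ gives a non-degenerate real-analytic Reeb flow satisfying \eqref{eq:nondeg}. Apply Proposition \ref{prop:count}, and let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Corollary B]
If $\htop=0$, this is Theorem A. Suppose $\htop>0$. By Newhouse's theorem \cite{Ne}, a $C^\infty$ flow on a closed manifold has a measure of maximal entropy. Lima and Sarig \cite{LS} proved that a smooth non-singular flow on a closed $3$-manifold, with positive entropy and a measure of maximal entropy, satisfies $P(T)\ge c\,e^{\htop T}/T$ for some $c>0$ and all large $T$. Together with Theorem A this gives the limit.
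\end{proof}

\begin{proof}[Proof of Corollary C]
The hypersurfaces in question correspond to the elements of $\X_+$ in case (a), with $Y$ an analytic unit cotangent bundle. By Theorem A almost all of them are non-degenerate and satisfy the upper bound. For a non-degenerate hypersurface over a $(\Lambda,\beta)$-energy hyperbolic manifold, the number of geometrically distinct closed Reeb orbits grows exponentially, by the final remark of \cite[Section 1]{MMP}. This is the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem D]
In case (c) we have $b=1$ in Theorem \ref{thm:nondeg}. Given a prime closed orbit through $y_0$ of period $\ell_0\le T$, consider the system \eqref{eq:system} with $q=1$. Lemma \ref{lem:newton} applies to it with $L=e^{CT}$. So no other closed orbit passes within $e^{-CT}$ of $y_0$ and has period within $e^{-CT}$ of $\ell_0$. Choosing one point on each orbit, we obtain an $e^{-CT}$-separated subset of $Y\times[0,T]$. Such a set has at most $e^{CT}$ elements, with a larger $C$.
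\end{proof}

\begin{proof}[Proof of Proposition E]
It suffices to let $v$ range over a closed ball $B\subseteq\R^l$. The compact set
\[
\{(p,q,v)\in\Sigma\times\Sigma\times B\,:\,\psi_v(q)=p\}
\]
is covered by finitely many open sets in each of which the equation can be written as $v'=g(p,q,v'')$. Here $v=(v',v'')$ is a splitting of the coordinates with $v'\in\R^{d+1}$, and $g$ is smooth with bounded derivative.

Let $T$ be a positive integer, $\varsigma$ one of the maps in Theorem \ref{thm:yomdin}, and $0\le j<T$ an integer. The map
\[
(x,\eta,v'')\mapsto\bigl(g(\varsigma(x),\phi_\eta\varsigma(x),v''),v''\bigr),\qquad x\in[0,1]^d,\ \eta\in[j,j+1],
\]
is defined on a subset of $\R^l$ of bounded measure, and has bounded derivative. Every pair counted by $n(\psi_v,T)$ gives a preimage of $v$ under one of these maps. By the area formula,
\[
\int_Bn(\psi_v,T)\,dv\le C'\,T\,e^{(\htop+\eps)T},
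\]
with $C'$ independent of $T$. By Markov's inequality and the Borel--Cantelli lemma, almost every $v$ satisfies $n(\psi_v,T)\le e^{(\htop+2\eps)T}$ for all large integers $T$. Letting $\eps\to0$ along a sequence completes the proof.
\end{proof}

\end{document}
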